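\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[On Regev's conjecture]{On Regev's conjecture for finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded factor, the codimensions $c_n(A)$ of polynomial identities of an arbitrary finite dimensional non-nilpotent algebra $A$, not necessarily associative, over a field of characteristic $0$. There exist $N\in\mathbb N$, $d\geqslant 1$, and $t_0,\ldots,t_{N-1}\in\frac12\mathbb Z$ such that $c_n(A)$ has the order $n^{t_r}d^n$ for $n\equiv r \pmod N$. The same is true for graded, differential, $G$-, and $H$-codimensions. If $A$ has zero annihilator, one can take $N=1$, so the weak form of Regev's conjecture holds for $A$. In general the period cannot be removed, and in positive characteristic the theorem fails. We also give a formula for $d$ and $t_r$ and find the order of growth of the colengths.
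\end{abstract}

\maketitle

\section{Introduction}

The codimensions $c_n(A)$ count the multilinear operations that can be expressed through the multiplication of an algebra $A$. Two conjectures have guided the study of their growth in characteristic $0$ (see~\cite{GZbook}). Amitsur's conjecture concerns the PI-exponent $d=\lim\sqrt[n]{c_n(A)}$. Regev's conjecture is finer. It predicts that $c_n(A)\sim Cn^td^n$ with $t\in\frac12\mathbb Z$, as is the case for matrix algebras~\cite{Regev}.

In 2008, A.~Berele and A.~Regev~\cite{Berele, BereleRegev} proved Regev's conjecture for associative PI-algebras with $1$. Together with~\cite{GZmonotone}, their work gives the weak form
\begin{equation}\label{EqWeak}
C_1n^td^n\leqslant c_n(A)\leqslant C_2n^td^n,\qquad t\in\tfrac12\mathbb Z,
\end{equation}
for all non-nilpotent associative PI-algebras. For affine algebras the number $t$ was computed in~\cite{AJK}. These results rest on Kemer's theory and on the rationality of Hilbert series of relatively free algebras~\cite{Belov}.

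Neither tool is available for general nonassociative algebras, and the work on them has concentrated on $d$. The PI-exponent is known to exist for finite dimensional Lie algebras~\cite{Zaicev}, Jordan and alternative algebras~\cite{GSZ}, and simple algebras~\cite{GZsuper}. It need not be an integer~\cite{GZsuper, ZR}. The typical estimate has the form $C_1n^{r_1}d^n\leqslant c_n(A)\leqslant C_2n^{r_2}d^n$ with unrelated $r_1$ and $r_2$ (see e.g.~\cite{Gordienko}). For an arbitrary finite dimensional algebra even the existence of $d$ is recorded as an open problem in~\cite{RZsuper, RZunital}.

We settle the question of whether~(\ref{EqWeak}) holds for all finite dimensional algebras. By Theorem~\ref{TheoremMain} in Section~\ref{SectionMain}, it holds on each residue class modulo some $N$, with the same $d$ for all classes. By Example~\ref{ExampleRank}, the number $t$ can really depend on the class. In Section~\ref{SectionFormula} we give a formula for $d$ and $t$. The proofs occupy Section~\ref{SectionProofs}.

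Our lower bound is based on the idea by which A.\,S.~Gordienko~\cite[Section~5]{Gordienko} avoided invariant Levi decompositions. One inserts into a nonzero product as many elements of the radical as possible. After that, a lifting modulo the radical behaves inside the product as if it respected the additional structure. In~\cite{Gordienko} this structure is a Hopf algebra action. Here it is the multiplication by traces, and the radical is taken in a graded sense, which lets us control the length of the product exactly.

Several other ingredients are borrowed too. Linking composition factors by a nonzero product comes from M.\,V.~Zaicev~\cite{Zaicev}. The absorption of traces by alternating polynomials is due to Yu.\,P.~Razmyslov~\cite{Razmyslov}, and Lemma~\ref{LemmaFinite} adapts a finiteness argument of C.~Procesi~\cite{Procesi}. Sums of character degrees over lattice points were estimated in~\cite{BereleRegev}. The count of boxes in our formula is modeled on the role of the Kemer index in~\cite{AJK}. Exponential polynomials were used to construct irregular representable algebras in~\cite{BBL}.

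\section{Polynomial identities and their codimensions}

By an \textit{algebra} we mean a vector space $A$ over a field $F$ with a set of linear operations $A\to A$ and bilinear operations $A\times A\to A$. No identities are assumed. A \textit{monomial} is an expression built from letters by these operations. Its \textit{length} is the number of occurrences of letters. We view a monomial as a rooted tree whose vertices are the occurrences of its submonomials.

Let $P_n(A)\subseteq\Hom_F(A^{\otimes n},A)$ be the span of the maps defined by the multilinear monomials in $x_1,\ldots,x_n$. This is the space of multilinear polynomials modulo the identities of $A$. The number $c_n(A):=\dim P_n(A)$ is the $n$th \textit{codimension} of $A$.

\begin{example}
If there is a single bilinear operation and no linear ones, we get the ordinary codimensions.
\end{example}

\begin{example}
If $A$ is a module algebra over a Hopf algebra $H$, take the operators from $H$ as linear operations. They can be moved to the letters of a monomial, so we get the $H$-codimensions of~\cite{Gordienko}. This includes differential codimensions and $G$-codimensions. If $A$ is graded by a group, the projections onto the homogeneous components give the graded codimensions.
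\end{example}

Every monomial of length $n+1\geqslant 2$ has a submonomial of length $2$. Hence
\begin{equation}\label{EqCherry}
c_{n+1}(A)\leqslant\binom{n+1}{2}c_2(A)\,c_n(A).
\end{equation}
We call $A$ \textit{nilpotent} if $c_n(A)=0$ for some $n$.

Let $F$ be of characteristic $0$ and $\dim A<\infty$. The character
$$\chi_n(A)=\sum_{\lambda\vdash n}m_\lambda\chi(\lambda)$$
of the $S_n$-module $P_n(A)$ is the $n$th \textit{cocharacter}, and $\ell_n(A):=\sum_\lambda m_\lambda$ is the $n$th \textit{colength}. If $\lambda$ has more than $\dim A$ parts, then $m_\lambda=0$. We denote the degree of $\chi(\lambda)$ by $f^\lambda$. Partitions are added as vectors, and characters are compared by their multiplicities. We write $a_n\asymp b_n$ if $a_n/b_n$ lies between two positive constants for all large $n$ under consideration.

The analog of the weak form of Regev's conjecture is the following statement.

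\begin{conjecture}
If $A$ is not nilpotent, then $c_n(A)\asymp n^td^n$ for some $d\geqslant 1$ and $t\in\frac12\mathbb Z$.
\end{conjecture}

\section{The order of growth}\label{SectionMain}

\subsection{Formulation of the theorems}

\begin{theorem}\label{TheoremMain}
Let $A$ be a finite dimensional non-nilpotent algebra over a field of characteristic $0$. Then there exist $N\in\mathbb N$, $d\geqslant1$, $t_0,\ldots,t_{N-1}\in\frac12\mathbb Z$, and $C_1,C_2>0$ such that
$$C_1n^{t_r}d^n\leqslant c_n(A)\leqslant C_2n^{t_r}d^n\quad\text{for all }n\in\mathbb N,\ n\equiv r\pmod N.$$
If $d=1$, then all $t_r$ are integers.
\end{theorem}

The colengths of a finite dimensional algebra are polynomially bounded~\cite{GMZ}. Our method gives their exact order as well.

\begin{theorem}\label{TheoremColength}
Let $A$ be as above and let $\mathcal F=\bigoplus_n\mathcal F_n$ be the free algebra of a finite rank $q\geqslant\dim A$ in the variety generated by $A$. Then on each residue class modulo a suitable $N$ we have $\ell_n(A)\asymp n^{k}$ and $\dim\mathcal F_n\asymp n^{k'}$, where $k,k'\in\mathbb Z_+$ depend on the class. In particular, the Gelfand--Kirillov dimension of $\mathcal F$ is an integer.
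\end{theorem}

Both theorems will be proved at the end of Subsection~\ref{SubsectionAsymptotics}. Since $d$ does not depend on $r$, Theorem~\ref{TheoremMain} includes the existence of the PI-exponent.

\begin{corollary}
Suppose in addition that no nonzero element of $A$ is annihilated by all left and right multiplications. Then the conjecture holds for $A$. In particular, it holds for finite dimensional unital algebras, simple algebras, and centerless Lie superalgebras.
\end{corollary}
\begin{proof}
Finitely many bilinear operations $\omega$ suffice to detect all nonzero elements. The map sending $f\in P_n(A)$ to the collection of all $\omega(f,x_{n+1})$ and $\omega(x_{n+1},f)$ is injective. Thus $c_n(A)\leqslant Cc_{n+1}(A)$ for some $C$, and $t_0\leqslant t_1\leqslant\ldots\leqslant t_{N-1}\leqslant t_0$.
\end{proof}

\subsection{Sharpness}

In the next example the field is arbitrary.

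\begin{example}\label{ExampleRank}
Let $Q$ be a finite dimensional commutative associative algebra with $1$, let $\varphi\in Q^*$, and let $B=(\beta_{ij})$ be a $k\times k$ matrix over $Q$. Denote by $D_l$ the matrix over $F$ obtained by applying $\varphi$ to the entries of the Kronecker power $B^{\otimes l}$. Let $A$ be the direct sum of $k$ copies $Q^{(1)},\ldots,Q^{(k)}$ of $Q$ and a space with the basis $a,a',z,b_i,b_i',b_i'',y_i$, $1\leqslant i\leqslant k$. For $v\in Q$ put
$$aa'=1^{(1)},\qquad b_i'b_i''=b_i,\qquad v^{(i)}y_j=(\beta_{ij}v)^{(i)},$$
$$v^{(i)}b_i=v^{(i+1)}\quad(i<k),\qquad v^{(k)}b_k=\varphi(v)z,$$
and let the other products be zero. Then, for $m:=2k+2$,
$$c_n(A)=\frac{n!}{(n-m)!}\,\rk D_{n-m}+O(n^{m-1}k^n).$$
\end{example}
\begin{proof}
The number $c_n(A)$ is the rank of the matrix whose rows are the multilinear monomials and whose columns are the coordinates of their values on tuples of basis elements. A nonzero product of basis elements has at most $m$ factors different from the $y_j$. The tuples with fewer than $m$ such factors give $O(n^{m-1}k^n)$ columns. Exactly $m$ such factors occur only in the left-normed products
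$$aa'\,y\ldots y\,(b_1'b_1'')\,y\ldots y\,(b_2'b_2'')\ldots y\ldots y\,(b_k'b_k'').$$
A monomial of this shape determines which variables receive the $m$ special elements. It also distributes the other variables among $k$ segments, and its values form the corresponding row of $D_{n-m}$. Therefore the remaining columns form a block diagonal matrix with $n!/(n-m)!$ blocks of rank $\rk D_{n-m}$.
\end{proof}

\begin{remark}
For $k=1$ the sequence $D_l$ is an arbitrary linear recurrent sequence. Taking $D_l=1+(-1)^l$ in characteristic $0$, we get a $9$-dimensional algebra with $c_n(A)\sim n^4$ for even $n$ and $c_n(A)=O(n^3)$ for odd $n$. So \textit{the conjecture is false without a period}. The same construction shows that Theorem~\ref{TheoremMain} implies the Skolem--Mahler--Lech theorem, which we use in the proof. Over $\mathbb F_p(y)$ the sequence $D_l=(1+y)^l-y^l-1$ vanishes exactly at the powers of $p$ (see~\cite{Lech}). Hence Theorem~\ref{TheoremMain} fails in characteristic $p$.
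\end{remark}

\begin{remark}
We do not prove that $c_n(A)/(n^{t_r}d^n)$ converges on residue classes. By Example~\ref{ExampleRank} with $Q=F\oplus\ldots\oplus F$, this would imply the convergence on residue classes of $k^{-n}\rk\sum_i\alpha_ig_i^{\otimes n}$ for every element $\sum_i\alpha_ig_i$ of the group algebra of $\GL_k(F)$.
\end{remark}

\section{A formula for $d$ and $t_r$}\label{SectionFormula}

The formation of $P_n(A)$ commutes with extensions of the base field. So from now on $F$ is algebraically closed of characteristic $0$ and $\dim A<\infty$.

\subsection{Blocks}

A \textit{context of degree $k$} is a monomial of length $k+1$ with one distinguished occurrence of a letter. Substituting elements of $A$ for the other $k$ letters, we get an operator on $A$. It is a product of linear operations and of operators $L_a$, $R_a$ of left and right multiplication with respect to the bilinear operations. Let $M_k\subseteq\End_F(A)$ be the span of all operators so obtained. Then $1\in M_0$ and $M_kM_l\subseteq M_{k+l}$. Put
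$$M:=\sum_{k\geqslant0}M_k\subseteq\End_F(A),\qquad \widetilde M:=\bigoplus_{k\geqslant0}M_k\quad\text{(external direct sum)}.$$
Let $J$ be the Jacobson radical of $M$.

We call an irreducible representation $\rho\colon M\to\End_F(V_\rho)$ \textit{null} if $\rho(M_k)=0$ for all $k>0$. If $\rho$ is not null, consider the graded ideal $\mathfrak p_\rho:=\bigoplus_k(M_k\cap\ker\rho)$ of $\widetilde M$. A \textit{block} is a class of non-null irreducible representations with the same $\mathfrak p_\rho$. We number the blocks by $1,\ldots,s$ and denote their ideals by $\mathfrak p_1,\ldots,\mathfrak p_s$.

Recall that for every $k$ there is a multilinear associative polynomial that is alternating in $k^2$ of its variables, takes only scalar values on $k\times k$ matrices, and does not vanish on them identically (\cite{Formanek}, \cite[Theorem~5.7.4]{GZbook}). We call it \textit{Regev's polynomial}.

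\begin{lemma}\label{LemmaIdeal}
Let $\rho$ be non-null and let $I=\bigoplus_kI_k\not\subseteq\mathfrak p_\rho$ be a graded ideal of $\widetilde M$. Then $\rho(v)=1$ for some $v\in I_k$, $k>0$. Moreover, $\rho(I_l)=\rho(M_l)$ for all large $l$.
\end{lemma}
\begin{proof}
Both $\sum_k\rho(I_k)$ and $\sum_{k>0}\rho(M_k)$ are nonzero ideals of the simple algebra $\End_F(V_\rho)$. Multiplying them, we get $\sum_{k>0}\rho(I_k)=\End_F(V_\rho)$. Hence we can take for $v$ a multiple of a value of Regev's polynomial on homogeneous elements of $I$ of positive degrees. Now $\rho(M_l)=\rho(vM_l)\subseteq\rho(I_{l+k})\subseteq\rho(M_{l+k})$. Since the dimensions are bounded, these inclusions are equalities for large $l$.
\end{proof}

\begin{lemma}\label{LemmaU}
There exist $N\in\mathbb N$ and $u_1,\ldots,u_s\in M_N$ such that
\begin{enumerate}
\item $\rho(u_i)$ is a nonzero scalar if $\rho$ belongs to the block $i$, and $\rho(u_i)=0$ for all other irreducible $\rho$;
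\item $A=\ker u_i\oplus u_iA$;
\item no ratio of two distinct nonzero eigenvalues of $u_i$ is a root of unity.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\mathfrak p_j\subsetneq\mathfrak p_i$. By the second part of Lemma~\ref{LemmaIdeal}, the ideal $\mathfrak p_i$ contains $M_l$ for all large $l$. This contradicts the first part, applied to $I=\widetilde M$ and the block $i$. Thus $\mathfrak p_j\not\subseteq\mathfrak p_i$ for $j\ne i$.

Fix $\rho$ in the block $i$. In $\widetilde M$ and in each $\mathfrak p_j$, $j\ne i$, choose a homogeneous element of positive degree that $\rho$ maps to $1$. Let $u_i$ be the product of these elements. It is central and nonzero modulo $\mathfrak p_i$, and (1) follows. Replacing the $u_i$ with suitable powers, we make their degrees equal and obtain (2) and (3).
\end{proof}

We fix these $N$ and $u_i$. Property (1) implies
\begin{equation}\label{EqRadical}
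u_i\,(M_k\cap\ker\rho)\subseteq M_{k+N}\cap J\quad\text{for all $\rho$ in the block $i$.}
\end{equation}
For $l\in\mathbb Z$ let $u_i^{[l]}$ be the operator that equals $u_i^l$ on $u_iA$ and $0$ on $\ker u_i$. Then $u_i^{[l]}=u_i^l$ for $l\geqslant1$. For every $l_0\geqslant1$, each $u_i^{[l]}$ is a linear combination of the powers $u_i^k$, $k\geqslant l_0$.

The idempotents $e_i:=u_i^{[0]}$ are orthogonal modulo $J$. Let $E$ be the unital algebra they generate. Lifting idempotents modulo the nilpotent ideal $E\cap J$, we get orthogonal idempotents $\varepsilon_0,\ldots,\varepsilon_s\in E$ with sum $1$ such that $\varepsilon_i-e_i\in J$ for $i\geqslant1$. The image of $\varepsilon_i$ in $E/Ee_iE$ is a nilpotent idempotent, so
\begin{equation}\label{EqEpsilon}
\varepsilon_i\in Ee_iE\quad\text{for }1\leqslant i\leqslant s.
\end{equation}

We write $i\to j$ if $\rho(L_a)\ne0$ or $\rho(R_a)\ne0$ for some $\rho$ in the block $i$, some $a\in Mu_jA$, and some bilinear operation. A set $S\subseteq\{1,\ldots,s\}$ is \textit{closed} if $i\in S$ and $i\to j$ imply $j\in S$. The \textit{closure} of a set is the least closed set containing it. We write $\rho\in S$ if the block of $\rho$ lies in $S$.

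\subsection{Trace algebras}

Fix $q\geqslant\dim A$. Let $K$ be the algebra of polynomial functions on the direct sum of $q$ copies of $A$. The projections onto the summands are the \textit{generic elements} $\xi_1,\ldots,\xi_q\in A\otimes K$. They generate the algebra $\mathcal F$ of Theorem~\ref{TheoremColength}.

The group $\GL_q(F)$ acts on $K$, and hence on $A\otimes K$, so that $V:=\langle\xi_1,\ldots,\xi_q\rangle_F$ is the natural module. Let $U$ be the subgroup of upper unitriangular matrices. Every multilinear map $A^{\otimes n}\to A$ induces a $\GL_q(F)$-homomorphism $V^{\otimes n}\to A\otimes K$. By Schur--Weyl duality, the multiplicity of $\chi(\lambda)$ in a submodule $P\subseteq\Hom_F(A^{\otimes n},A)$ is the dimension of the space of $U$-invariant vectors of weight $\lambda$ in $\sum_{f\in P}f(V^{\otimes n})$. For $P=P_n(A)$ this sum is $\mathcal F_n$.

A context of degree $k$ filled with generic elements and elements of $A$ defines an element of $M_k\otimes K$. We call it \textit{generic} if only generic elements are used. Extend each $\rho$ by $K$-linearity. We introduce the following unital subalgebras of $K$:
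\begin{itemize}
\item $T_\rho$ is generated by $\tr\rho(X)$ for all generic contexts $X$;
\item $T_S$ is generated by all $T_\rho$, $\rho\in S$;
\item $C_S$ is generated by those homogeneous elements of the algebras $T_\rho$, $\rho\in S$, whose degrees are divisible by $N$.
\end{itemize}
They are graded $\GL_q(F)$-invariant domains. If $S\ne\varnothing$, then $C_S$ has a nonzero component of degree $N$, since $\tr\rho(u_i)\ne0$ for $\rho$ in the block $i$.

Let $a_S(\nu)$ be the dimension of the component of weight $\nu$ in $C_S^U$. Let $h_S$ be the largest number of parts of a partition $\nu$ with $a_S(\nu)\ne0$. For a partition $\lambda$ with at most $q$ parts put
$$b_S(\lambda):=\sum_{i>h_S}\lambda_i,\qquad \chi_n^{S,\lambda}:=\sum_{\nu\,\vdash\,n-|\lambda|}a_S(\nu)\,\chi(\lambda+\nu).$$
Note that $\chi_n^{S,\lambda}=0$ unless $n\equiv|\lambda|\pmod N$. In Lemma~\ref{LemmaAsymptotics} we show that for every nonempty closed $S$ there exist $d_S\geqslant1$ and $\tau_S\in\frac12\mathbb Z$ such that
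$$\sum_{\nu\vdash n}a_S(\nu)f^\nu\asymp n^{\tau_S}d_S^{\,n}\quad\text{for $n$ divisible by $N$.}$$

\subsection{The formula}

A \textit{labeled monomial} is a monomial whose vertices carry labels from $\{0,\ldots,s\}$. To evaluate it, we apply $\varepsilon_i$ at every vertex with the label $i$. Its \textit{support} is the closure of the set of its nonzero labels.

Let $S$ be a nonempty closed set and $\lambda\vdash m$. We say that $(S,\lambda)$ is \textit{admissible} if some multilinear labeled monomial of length $m$ with the support $S$ does not vanish on some $U$-invariant tensor $\eta\in V^{\otimes m}$ of weight $\lambda$.

\begin{theorem}\label{TheoremFormula}
Theorem~\ref{TheoremMain} holds with the number $N$ from Lemma~\ref{LemmaU} and
$$(d,t_r)=\max\bigl(d_S,\ \tau_S+b_S(\lambda)\bigr),$$
where the maximum is taken in the lexicographic order over all admissible pairs $(S,\lambda)$ with $|\lambda|\equiv r\pmod N$.
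\end{theorem}

\section{Proofs of the theorems}\label{SectionProofs}

\subsection{$S_n$-cocharacters and upper bound}

Let $S$ be closed and $\varepsilon_S:=\varepsilon_0+\sum_{i\in S}\varepsilon_i$. For a monomial $w$ in generic elements, let $w^{\leqslant S}\in A\otimes K$ be the value obtained by applying $\varepsilon_S$ at every vertex. For a generic context $X$ we define $X^{\leqslant S}\in M\otimes K$ in the same way. Let $\mathcal F^{\leqslant S}$ be the span of all $w^{\leqslant S}$.

\begin{lemma}\label{LemmaFinite}
If $S$ is closed, then $T_S$ is a finitely generated algebra and $T_S\mathcal F^{\leqslant S}$ is a finitely generated $T_S$-module.
\end{lemma}
\begin{proof}
The difference $w-w^{\leqslant S}$ is a sum of labeled monomials, each having a nonzero label outside $S$. By~(\ref{EqEpsilon}), it lies in $\sum_{j\notin S}Mu_jA\otimes K$. Let $\rho\in S$. Since $S$ is closed, $\rho$ kills the operators of multiplication by this difference. Also $\rho(\varepsilon_S)=1$. Hence
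\begin{equation}\label{EqSameTrace}
\rho(X^{\leqslant S})=\rho(X)\quad\text{for $\rho\in S$ and all generic contexts $X$.}
\end{equation}
If $X$ has positive degree, all other irreducible representations kill $X^{\leqslant S}$. So the trace of $X^{\leqslant S}$ on $A\otimes K$ belongs to the ideal $T^+\subset T_S$ of elements without constant term.

Let $\mathcal B$ be the $T_S$-span of the operators $X^{\leqslant S}$ for all generic $X$ of positive degree. It is an associative algebra. By the Cayley--Hamilton theorem, $b^{\dim A+1}\in T^+\mathcal B$ for all $b\in\mathcal B$. By the Nagata--Higman theorem~\cite[Section~8.3]{Drensky}, a nil algebra of bounded index in characteristic $0$ is nilpotent. Thus $\mathcal B^k\subseteq T^+\mathcal B$ for some $k$.

A monomial $w$ of length greater than $2^k$ has a branch with at least $k$ bilinear operations. Hence $w^{\leqslant S}\in\mathcal B^k\mathcal F^{\leqslant S}\subseteq T^+\mathcal F^{\leqslant S}$. By induction on the degree, $T_S\mathcal F^{\leqslant S}$ is generated by its elements of degree at most $2^k$. They span a finite dimensional space.

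Now let $X$ have degree greater than $k2^k$. Either $X$ is a product of $k$ contexts of positive degree, or it has a factor $L_w$ or $R_w$ with $w$ of length greater than $2^k$. In both cases $X^{\leqslant S}\in T^+\mathcal B$. By~(\ref{EqSameTrace}), $\tr\rho(X)\in(T^+)^2$ for all $\rho\in S$. So $T_S$ is generated by elements of bounded degree.
\end{proof}

The algebra $T_S$ is integral over $C_S$, so it is a finite $C_S$-module. By the Artin--Tate lemma, $C_S$ is finitely generated.

We use the theorem of Had\v ziev and Grosshans~\cite[Theorem~9.4]{Grosshans}: if $\GL_q(F)$ acts rationally on a finitely generated commutative algebra $C$, then $C^U$ is finitely generated. Let $W$ be a finitely generated $C$-module with a compatible rational action. Applying the theorem to $C\oplus W$ with $W^2=0$, we see that $W^U$ is a finitely generated $C^U$-module.

\begin{lemma}\label{LemmaUpper}
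There is a finite list of admissible pairs $(S_j,\lambda^{(j)})$, possibly with repetitions, such that $\chi_n(A)\leqslant\sum_j\chi_n^{S_j,\lambda^{(j)}}$ for all large $n$.
\end{lemma}
\begin{proof}
For a closed $S$ let $w^S$ be the sum of the values of all labelings of $w$ with the support $S$. The span $\mathcal F^S$ of all $w^S$ is a $\GL_q(F)$-module. We have
$$w=\sum_Sw^S,\qquad w^{\leqslant S}=\sum_{S'\subseteq S}w^{S'},$$
where the sums run over closed sets. The first equality gives $\mathcal F\subseteq\sum_S\mathcal F^S$. The second one gives, by induction, $\mathcal F^S\subseteq\sum_{S'\subseteq S}\mathcal F^{\leqslant S'}$. Since $T_{S'}\subseteq T_S$, Lemma~\ref{LemmaFinite} shows that $C_S\mathcal F^S$ is a finitely generated $C_S$-module. In particular, $\mathcal F^\varnothing$ is finite dimensional and can be ignored for large $n$.

Let $S\ne\varnothing$. The $C_S^U$-module $(C_S\mathcal F^S)^U$ is Noetherian. Hence its submodule $C_S^U(\mathcal F^S)^U$ is generated by finitely many nonzero weight vectors from $(\mathcal F^S)^U$. Let $\lambda^{(j)}$ be their weights. The space $\mathcal F^S$ lies in the sum of the images of multilinear labeled monomials with the support $S$. By complete reducibility, all $(S,\lambda^{(j)})$ are admissible. The component of weight $\mu$ in $(\mathcal F^S)^U$ has dimension at most $\sum_ja_S(\mu-\lambda^{(j)})$. It remains to sum over $S$.
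\end{proof}

\subsection{Lower bound}

Fix an admissible pair $(S,\lambda)$, $\lambda\vdash m$, and a tensor $\eta$ as in the definition.

Consider a linear combination of monomials with the following properties. Each of them is multilinear in $x_1,\ldots,x_m$. Its other letters are elements of $A$, which we call \textit{constants}. The number of constants is the same for all the monomials and is divisible by $N$. Finally, each monomial contains each of $p$ new symbols of linear operations $Y_1,\ldots,Y_p$ exactly once. Evaluating this combination on $\eta$, we get a $K$-multilinear map
$$\Phi\colon(M\otimes K)^p\to A\otimes K.$$
We assign to the arguments $Y_1,\ldots,Y_p$ some \textit{types} $i_1,\ldots,i_p\in\{1,\ldots,s\}$ and call $\Phi$ a \textit{frame}. Put $v_k:=u_{i_k}$ and
$$\alpha(l_1,\ldots,l_p):=\Phi\bigl(v_1^{[l_1]},\ldots,v_p^{[l_p]}\bigr),\qquad l_k\in\mathbb Z.$$
All these vectors are $U$-invariant of weight $\lambda$. The frame is \textit{nonvanishing} if one of them is nonzero. In this case there are nonzero ones with all $l_k$ arbitrarily large.

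Let $M':=\sum_lM_{lN}$ and $J':=\sum_l(M_{lN}\cap J)$. Then $J'$ is a nilpotent ideal of $M'$. It may be smaller than $M'\cap J$. The frame is \textit{saturated} if
\begin{equation}\label{EqSaturated}
\Phi(v_1Z_1,\ldots,v_pZ_p)=0\quad\text{whenever all $Z_k\in M'$ and some $Z_k\in J'$.}
\end{equation}
This is the counterpart of the maximality condition in the proof of~\cite[Lemma~5]{Gordienko}.

\begin{lemma}\label{LemmaFrame}
Let $\rho_1,\ldots,\rho_p$ be all the representations in the blocks from $S$. Then there is a saturated nonvanishing frame with $p$ arguments such that $i_k$ is the block of $\rho_k$.
\end{lemma}
\begin{proof}
Take the labeled monomial from the definition of an admissible pair and write each $\varepsilon_i$ as a linear combination of words in $e_1,\ldots,e_s$. By~(\ref{EqEpsilon}), for $i\geqslant1$ we may use only words that contain $e_i$. Some term of the expansion does not vanish on $\eta$. Replace each occurrence of an $e_j$ in this term with an argument of type $j$. We get a nonvanishing frame such that the closure of its set of types contains $S$.

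Every nonvanishing frame can be made saturated without changing the types. Indeed, choose $c_1,\ldots,c_p\geqslant0$ with the maximal sum such that
$$\Phi\bigl(v_1(J')^{c_1},\ldots,v_p(J')^{c_p}\bigr)\ne0,\qquad (J')^0:=M'.$$
Then $\Phi(v_1Z_1,\ldots,v_pZ_p)\ne0$ for some $Z_k\in(J')^{c_k}$, each lying in one of the spaces $M_{lN}$. The frame $\Phi(Y_1Z_1,\ldots,Y_pZ_p)$ is nonvanishing. It is saturated by the maximality.

Let $\Phi$ be saturated and nonvanishing and let, say, $i_1\to j$. We show how to add an argument of type $j$. Let $I$ be the graded ideal of $\widetilde M$ generated by all $L_a,R_a\in M_{k+N+1}$ where $a=Zu_jb$, $Z\in M_k$, $b\in A$. Then $I\not\subseteq\mathfrak p_{i_1}$. Choose large $l_k$ with $\alpha(l_1+2,l_2,\ldots,l_p)\ne0$. By Lemma~\ref{LemmaIdeal}, $v_1^{l_1}$ is congruent modulo $\mathfrak p_{i_1}$ to some $y\in I_{l_1N}$. By~(\ref{EqRadical}), $v_1(v_1^{l_1}-y)\in J'$. Now~(\ref{EqSaturated}) gives
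$$\Phi(v_1^2y,v_2^{l_2},\ldots,v_p^{l_p})=\alpha(l_1+2,l_2,\ldots,l_p)\ne0.$$
The left-hand side stays nonzero when $y$ is replaced with one of its summands, say $Z'L_{Zu_jb}Z''$, where $Z,Z',Z''$ are homogeneous and the total degree is $l_1N$. Hence
$$\Phi(Y_1Z'L_{ZY_{p+1}b}Z'',Y_2,\ldots,Y_p)$$
is a nonvanishing frame with $(l_1-1)N$ new constants and a new argument of type $j$.

Alternating these two steps, we get a nonvanishing frame whose types include $S$. We can split an argument into a product of several arguments of the same type. We can also remove an argument by substituting a suitable positive power of $v_k$. Both operations preserve nonvanishing, so we can obtain exactly the required types. Finally, we saturate once more.
\end{proof}

\begin{lemma}\label{LemmaTraces}
There is a number $k_0$ with the following property. Let $\rho$ belong to a block $i$, let $g\in T_\rho$ be homogeneous of degree $aN$, and let $l\geqslant a+k_0$. Then there is a linear combination $Y$ of contexts of degree $lN$, each filled with $aN$ generic elements and $(l-a)N$ constants, such that
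$$u_iY\equiv g\,u_i^{l+1}\pmod{J'\otimes K}.$$
\end{lemma}
\begin{proof}
Let $k:=\dim V_\rho$ and let $c$ be Regev's polynomial, alternating in $y_1,\ldots,y_{k^2}$. The operator of left multiplication by a matrix $X$ on $k\times k$ matrices has the trace $k\tr X$. Therefore
$$\sum_{j=1}^{k^2}c(y_1,\ldots,Xy_j,\ldots,y_{k^2};\ldots)=k\,\tr(X)\,c(y_1,\ldots,y_{k^2};\ldots)$$
for matrices over $K$. As in Lemma~\ref{LemmaIdeal}, some value $c_0\in M_{k'}$ of $c$ on homogeneous elements satisfies $\rho(c_0)=1$.

The element $g$ is a linear combination of products of traces. Applying the identity once for each factor, we get a linear combination $Y'$ of contexts with $aN$ generic elements and $k'$ constants such that $\rho(Y')=g\cdot1$. For $l\geqslant a+k'$, a scalar multiple $Y$ of $Y'c_0^{N-1}u_i^{l-a-k'}$ satisfies $\rho(Y)=g\rho(u_i^l)$. So $Y-gu_i^l\in(M_{lN}\cap\ker\rho)\otimes K$, and we apply~(\ref{EqRadical}). Take for $k_0$ the maximum of $k'$ over all $\rho$.
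\end{proof}

We need the Skolem--Mahler--Lech theorem~\cite{Lech} in the following form. Let $\gamma_1,\ldots,\gamma_k$ be nonzero elements of a field of characteristic $0$ such that no $\gamma_i/\gamma_j$, $i\ne j$, is a root of unity. If polynomials $Q_1,\ldots,Q_k$ are not all zero, then $\sum_iQ_i(l)\gamma_i^l\ne0$ for all large $l\in\mathbb N$.

\begin{lemma}\label{LemmaLower}
For every admissible pair $(S,\lambda)$ there is a number $\varkappa\in\mathbb N$, divisible by $N$, such that
$$\chi_{n-\varkappa}^{S,\lambda}\leqslant(\dim A)^\varkappa\,\chi_n(A)\bigr|_{S_{n-\varkappa}}\quad\text{for all large }n.$$
\end{lemma}
\begin{proof}
Take the frame $\Phi$ from Lemma~\ref{LemmaFrame}. Let $n_0\equiv m\pmod N$ be the length of its monomials. We may assume that $n=n_0+LN$ with $L\in\mathbb N$, since otherwise the left-hand side is zero. Put
$$W_L:=\langle\alpha(l_1,\ldots,l_p)\mid l_k\in\mathbb Z,\ l_1+\ldots+l_p=L\rangle_F.$$
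Fix $l_2,\ldots,l_p$ such that $\alpha(l,l_2,\ldots,l_p)$ is not identically zero as a function of $l$. Its coordinates have the form $\sum_iQ_i(l)\gamma_i^l$ where $\gamma_i$ are the nonzero eigenvalues of $v_1$. By Lemma~\ref{LemmaU}(3) and the Skolem--Mahler--Lech theorem, $W_L\ne0$ for all large $L$.

Next we show that $W_L$ is spanned by the values of $\alpha$ in any box of a fixed size. The algebra $v_kF[v_k]$ has the identity element $v_k^{[0]}$, and $v_k$ is invertible in it. Let $D$ be the dimension of the tensor product of these $p$ algebras and let $y_k$ be the image of $v_k$ in this product. If $\sum_kl_k=L$, then $\alpha(l_1,\ldots,l_p)$ is the image of $y_p^L\prod_{k<p}(y_k/y_p)^{l_k}$ under a fixed linear map. Every power of $y_k/y_p$ is a linear combination of any $D$ consecutive powers. Thus, for any integers $b_1,\ldots,b_{p-1}$, the space $W_L$ is spanned by those of its generators for which $b_k\leqslant l_k<b_k+D$, $k<p$.

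Put $k_1:=p(k_0+2+D)$ and $\varkappa:=n_0-m+k_1N$. The component of $C_S$ of degree $(L-k_1)N=n-\varkappa-m$ is spanned by products $g_1\ldots g_p$ where $g_k\in T_{\rho_k}$ has degree $a_kN$ and $\sum_ka_k=L-k_1$. Fix such a product. Taking $b_k=a_k+k_0+2$ above, we see that $W_L$ is spanned by vectors $\alpha(l_1,\ldots,l_p)$ with $\sum_kl_k=L$ and $l_k\geqslant a_k+k_0+2$ for all $k\leqslant p$.

For such $l_k$, let $Y_k$ be given by Lemma~\ref{LemmaTraces} for $g_k$ and $l_k-2$. Since $\Phi$ is saturated, the error terms disappear:
$$\Phi(v_1^2Y_1,\ldots,v_p^2Y_p)=g_1\ldots g_p\,\alpha(l_1,\ldots,l_p).$$
The left-hand side is a linear combination of monomials of length exactly $n$, with $n-\varkappa$ generic elements and $\varkappa$ constants.

Let $P\subseteq\Hom_F(A^{\otimes(n-\varkappa)},A)$ be spanned by the maps obtained from $P_n(A)$ by substituting constants for the last $\varkappa$ variables. We have shown that $gW_L\subseteq\sum_{f\in P}f(V^{\otimes(n-\varkappa)})$ for all $g\in C_S$ of degree $n-\varkappa-m$. Choose $0\ne w\in W_L$. The map $g\mapsto gw$ is injective, and it sends $U$-invariant vectors of weight $\nu$ to $U$-invariant vectors of weight $\lambda+\nu$. So the character of $P$ is at least $\chi_{n-\varkappa}^{S,\lambda}$. On the other hand, $P$ is a quotient of the sum of $(\dim A)^\varkappa$ copies of $P_n(A)$ as an $S_{n-\varkappa}$-module.
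\end{proof}

\subsection{Asymptotics}\label{SubsectionAsymptotics}

We use Hoffman's bound~\cite{Hoffman}: if a finite system of linear equations and non-strict inequalities is solvable, then the distance from any point to its solution set is at most a constant times the largest violation of a constraint at that point.

\begin{lemma}\label{LemmaAsymptotics}
Let $S$ be a nonempty closed set. Then there exist $d_S\geqslant1$ and $\tau_S\in\frac12\mathbb Z$ such that for every partition $\lambda$ with at most $q$ parts
\begin{equation}\label{EqSum}
\sum_{\nu\vdash n}a_S(\nu)f^{\lambda+\nu}\asymp n^{\tau_S+b_S(\lambda)}d_S^{\,n}\quad\text{for $n$ divisible by $N$.}
\end{equation}
If $d_S=1$, then $\tau_S\in\mathbb Z$.
\end{lemma}
\begin{proof}
Let $h:=h_S$. Since $C_S^U$ is a finitely generated domain, its weights form a finitely generated monoid in $\mathbb Z_+^h$. The convex hull $\Delta$ of the points $\nu/|\nu|$, where $\nu\ne0$ is a weight, is a polytope. Each point of $\Delta$ is a limit of such points with $|\nu|\to\infty$.

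The strictly concave function $\mathcal H(x):=-\sum_jx_j\log x_j$ attains its maximum on $\Delta$ at a unique point $\pi$. All $\pi_j$ are positive, since $\Delta$ contains a point with positive coordinates and $-x\log x$ has infinite derivative at $0$. Put $d=d_S:=\exp\mathcal H(\pi)$. We call a quantity \textit{negligible} if it is $O(d_0^n)$ for some $0<d_0<d$.

\textit{Step 1: the degrees of characters.} For a weight $\nu\vdash n$ put
$$\psi(\nu):=\exp\bigl(n\mathcal H(\nu/n)\bigr)\prod_{1\leqslant j<j'\leqslant h}(\nu_j-\nu_{j'}+1).$$
Recall that for a partition $\mu$ with at most $q$ parts
$$f^\mu=\frac{|\mu|!}{\mu_1!\ldots\mu_q!}\prod_{1\leqslant j<j'\leqslant q}\frac{\mu_j-\mu_{j'}+j'-j}{\mu_j+j'-j}.$$
So both $f^{\lambda+\nu}$ and $\psi(\nu)$ are at most $\exp(n\mathcal H(\nu/n))$ times a polynomial in $n$. The sum $\sum_{\nu\vdash n}a_S(\nu)$ is polynomially bounded. Hence the weights with $\nu/n$ outside a fixed neighborhood of $\pi$ contribute negligibly, whether we sum $f^{\lambda+\nu}$ or $\psi(\nu)$. For $\nu_h\geqslant\pi_hn/2$, Stirling's formula gives, uniformly in $\nu$,
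\begin{equation}\label{EqStirling}
f^{\lambda+\nu}\asymp n^{b_S(\lambda)+(1-h^2)/2}\,\psi(\nu).
\end{equation}
It remains to estimate $\sum_{\nu\vdash n}a_S(\nu)\psi(\nu)$.

\textit{Step 2: splitting the sum.} Present $C_S^U$ as a quotient of a polynomial ring on weight vectors of positive degrees. The monomials outside an initial ideal form a basis. Membership in a monomial ideal does not change when an exponent that is already large increases. So the basis splits into finitely many families, in each of which some exponents are fixed and the others run independently over arithmetic progressions. We choose the differences so that every step raises the degree by the same number $L$. The weights in one family, with multiplicities, are then
$$\nu=\mu+k_1\nu^{(1)}+\ldots+k_p\nu^{(p)},\qquad k\in\mathbb Z_+^p,$$
where $\mu$ and $\nu^{(i)}$ are weights and $|\nu^{(i)}|=L$. Here $n=|\mu|+mL$ with $m:=\sum_ik_i$. Put
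$$Z:=\Bigl\{z\in\mathbb R^p\Bigm|z_i\geqslant0,\ \sum_iz_i=1,\ \sum_iz_i\nu^{(i)}=L\pi\Bigr\}.$$
If $Z=\varnothing$, the contribution of the family is negligible. Since $\pi$ is a limit of normalized weights, $Z\ne\varnothing$ for at least one family.

\textit{Step 3: a family with $Z\ne\varnothing$.} Consider the linear form $\ell(x):=\sum_jx_j\log(d\pi_j)$. For $x\in\Delta$ we have
$$\mathcal H(\pi)-\mathcal H(x)=\ell(x)+\sum_jx_j\log(x_j/\pi_j).$$
The last sum lies between two positive multiples of $\|x-\pi\|^2$. Moreover, $\ell(\pi)=0$, and $\ell\geqslant0$ on $\Delta$ because $\pi$ is the point of maximum. By Hoffman's bound, $\|\sum_ik_i\nu^{(i)}-mL\pi\|$ lies between two positive multiples of $\dist(k,mZ)$. Put
$$\mathcal E(k):=\sum_{i\,:\,\ell(\nu^{(i)})>0}k_i+\frac{\dist(k,mZ)^2}{m}.$$
Then there are constants $c,C>0$ such that
\begin{equation}\label{EqGauss}
c\,d^n\exp(-C\mathcal E(k))\leqslant\exp\bigl(n\mathcal H(\nu/n)\bigr)\leqslant Cd^n\exp(-c\,\mathcal E(k)).
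\end{equation}

Let $\theta_i:=1$ if $z_i>0$ for some $z\in Z$, let $\theta_i:=0$ if $\ell(\nu^{(i)})>0$, and let $\theta_i:=\frac12$ otherwise. The first two cases exclude each other, since $\sum_iz_i\ell(\nu^{(i)})=0$ on $Z$. For $j<j'$ let $\theta_{jj'}$ be the largest $\theta_i$ such that $\nu^{(i)}_j>\nu^{(i)}_{j'}$, or $0$ if there is no such $i$. Let $e:=\dim Z$ and let $e'+1$ be the number of $i$ with $\theta_i>0$. We claim that
\begin{equation}\label{EqFamily}
\sum_{k_1+\ldots+k_p=m}\psi(\nu)\asymp m^\sigma d^n,\qquad\sigma:=\frac{e+e'}2+\sum_{j<j'}\theta_{jj'}\in\tfrac12\mathbb Z.
\end{equation}

For $R\in\mathbb N$ consider the points $k$ with $\mathcal E(k)\leqslant R$. They satisfy $k_i\leqslant Rm^{\theta_i}$, so $\nu_j-\nu_{j'}+1=O(Rm^{\theta_{jj'}})$. The set $mZ$ is covered by $O(m^{e/2})$ balls of radius $\sqrt m$. Within the distance $R\sqrt m$ of one ball, there are $O(R)$ choices for each $k_i$ with $\theta_i=0$. There are $O(R\sqrt m)$ choices for each of $e'$ other coordinates, and the last coordinate is then determined. Thus the number of these points is $O(R^pm^{(e+e')/2})$. Summing~(\ref{EqGauss}) over the shells $R-1\leqslant\mathcal E(k)<R$, we obtain the upper bound in~(\ref{EqFamily}).

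For the lower bound, take a closed $e$-dimensional ball $Z'$ in the relative interior of $Z$. If $\theta_i=1$, then $z_i$ is bounded away from $0$ on $Z'$. Choose $\asymp m^{e/2}$ points $z\in mZ'$ at mutual distances at least $10p\sqrt m$, and fix $i_0$ with $\theta_{i_0}=1$. For each $z$ take all integer vectors $k$ with the sum $m$ such that
$$k_i=0\ \text{ if }\theta_i=0,\qquad z_i+\sqrt m\leqslant k_i\leqslant z_i+2\sqrt m\ \text{ if }\theta_i>0,\ i\ne i_0.$$
For large $m$ we get $\asymp m^{(e+e')/2}$ distinct points of $\mathbb Z_+^p$. At these points $\mathcal E(k)$ is bounded and $k_i\asymp m^{\theta_i}$ whenever $\theta_i>0$. Since $\mu$ and all $\nu^{(i)}$ are partitions, there is no cancellation in $\nu_j-\nu_{j'}$. Hence $\nu_j-\nu_{j'}+1\asymp m^{\theta_{jj'}}$, and~(\ref{EqFamily}) follows from~(\ref{EqGauss}).

\textit{Step 4: conclusion.} Let $\tau_S$ be $(1-h^2)/2$ plus the largest $\sigma$ over the families with $Z\ne\varnothing$. By~(\ref{EqStirling}) and~(\ref{EqFamily}), the upper bound in~(\ref{EqSum}) holds for all large $n$, and the lower bound holds on some arithmetic progression of multiples of $N$.

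There is a weight $\nu'\vdash N$. We have $a_S(\nu+\nu')\geqslant a_S(\nu)$ since $C_S^U$ is a domain, and $f^{\lambda+\nu+\nu'}\geqslant f^{\lambda+\nu}$ by the branching rule. So the left-hand side of~(\ref{EqSum}) does not decrease when $n$ is replaced with $n+N$. This extends the lower bound to all large multiples of $N$.

Finally, if $d=1$, then $h=1$. In this case $Z$ is the whole simplex, $e=e'$, and $\tau_S\in\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{TheoremMain} and~\ref{TheoremFormula}]
Let $n\equiv r\pmod N$. By Lemma~\ref{LemmaAsymptotics}, the degree of $\chi_n^{S,\lambda}$ has the order $n^{\tau_S+b_S(\lambda)}d_S^{\,n}$ if $|\lambda|\equiv r\pmod N$. Otherwise it is zero. Since $A$ is not nilpotent, the list from Lemma~\ref{LemmaUpper} contains pairs with $|\lambda|\equiv r\pmod N$. Let $(d_r,t_r)$ be the largest value of $(d_S,\tau_S+b_S(\lambda))$ on these pairs. Then $c_n(A)=O(n^{t_r}d_r^n)$.

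By Lemma~\ref{LemmaLower}, $n^{\tau_S+b_S(\lambda)}d_S^{\,n}=O(c_n(A))$ for every admissible pair with $|\lambda|\equiv r\pmod N$. Therefore $c_n(A)\asymp n^{t_r}d_r^n$, and $(d_r,t_r)$ is the maximum over all such pairs.

Inequality~(\ref{EqCherry}) implies $d_0\geqslant d_1\geqslant\ldots\geqslant d_{N-1}\geqslant d_0$, so all $d_r$ are equal. Since $c_n(A)>0$ for all $n$, the constants can be adjusted to cover small $n$. The claim for $d=1$ follows from the last part of Lemma~\ref{LemmaAsymptotics}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremColength}]
Apply to the inequalities of Lemmas~\ref{LemmaUpper} and~\ref{LemmaLower} two linear functionals. The first sends every $\chi(\mu)$ to $1$. The second sends $\chi(\mu)$ to the dimension of the irreducible $\GL_q(F)$-module of highest weight $\mu$. They send $\chi_n(A)$ to $\ell_n(A)$ and $\dim\mathcal F_n$, respectively.

By Weyl's formula, the second value has the order $\prod_{i<j\leqslant q}(\mu_i-\mu_j+1)$. So it changes by a bounded factor when a bounded number of boxes is added or removed. Also, the restriction of $\chi(\mu)$ to $S_{n-\varkappa}$ has at most $q^\varkappa$ irreducible constituents. Thus $\ell_n(A)$ is bounded above by a finite sum of shifted Hilbert functions of algebras $C_S^U$. It is bounded below by a positive multiple of each of them, shifted further by a multiple of $N$. Up to constant factors, the same holds for $\dim\mathcal F_n$ and the algebras $C_S$.

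For $S\ne\varnothing$ these algebras are finitely generated graded domains, concentrated in degrees divisible by $N$ and nonzero in degree $N$. On multiples of $N$ the Hilbert function of such a domain has the order $n^{k-1}$, where $k\geqslant1$ is its Krull dimension. The theorem follows.
\end{proof}

\end{document}
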